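\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ad}{\mathrm{Ad}}

\begin{document}
\title{Nowhere continuous harmonic maps from the disc, with applications to
conformally invariant variational problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a weakly harmonic map of finite energy from the unit disc in
$\R^2$ into a smooth complete manifold which is continuous at no point. It
follows that Hildebrandt's conjecture, proved by Rivi\`ere for coefficients
with bounded derivatives, fails under every modulus of continuity weaker than
Lipschitz, even for smooth coefficients. We also show that a weakly harmonic
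map from the disc into any properly embedded target is smooth exactly where
its Hopf differential is holomorphic.
\end{abstract}

\section{Introduction}

Let $N$ be a smooth submanifold of $\R^m$ with second fundamental form $\II$,
and write $B_1$ for the unit disc in $\R^2$. A map $u\in W^{1,2}(B_1,N)$ is
\emph{weakly harmonic} if the right-hand side of
\begin{equation}\label{hm}
\Delta u=\II(u)(\nabla u,\nabla u):=\sum_{i=1}^2\II(u)(\partial_iu,\partial_iu)
\end{equation}
lies in $L^1(B_1)$ and the equation holds in the sense of distributions.
H\'elein \cite{helein} proved that such a map is smooth whenever $N$ is
compact. Rivi\`ere \cite{riviere} later put \eqref{hm} in the form
$-\Delta u=\Omega\cdot\nabla u$ with $\Omega$ antisymmetric, and showed that
this forces continuity as soon as $\Omega\in L^2$. Since
$|\Omega|\le C|\II(u)||\nabla u|$, his argument covers every target with
bounded second fundamental form. Some further non-compact targets with
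symmetries were treated by Zhu \cite{zhu}. Minimisers, on the other hand, need
no bound on curvature of any kind. Morrey \cite{morrey} proved that they are
smooth in every homogeneously regular manifold, for instance in $\R^m$ with
any smooth metric uniformly equivalent to the Euclidean one.

This leaves the question of whether a weakly harmonic map from a surface into
an arbitrary complete manifold is regular, at least on some open set, or at
least for the targets of Morrey. As far as we know this has not been decided.
We show that all such statements are false.

\begin{theorem}\label{main}
There exist a smooth, properly embedded submanifold $N\subset\R^{10}$,
diffeomorphic to $\R\times SO(3)$, and a weakly harmonic map
$u\in W^{1,2}(B_1,N)$ with constant boundary values which is essentially
unbounded on every non-empty open subset of $B_1$. In particular, $u$ is
nowhere continuous.
\end{theorem}

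By restricting $u$ to small discs and rescaling, we obtain nowhere continuous
solutions of arbitrarily small energy.

Our main application concerns the conjecture of Hildebrandt \cite{hildebrandt}
that critical points of continuously differentiable, elliptic, conformally
invariant Lagrangians in two dimensions are continuous. The basic example is
$$E_g(u)=\int_{B_1}g_{ij}(u)\,\nabla u^i\cdot\nabla u^j,$$
where $g$ is a metric on $\R^m$ uniformly equivalent to the Euclidean metric
$I$. Rivi\`ere's solution of the conjecture \cite{riviere} applies when
$\nabla g$ is bounded (see \cite[Theorem 1.2]{zhu} for a version of his
theorem suited to $E_g$). This bound is often left implicit, but it cannot be
relaxed. We call $u\in W^{1,2}(B_1,\R^m)$ a \emph{critical point} of $E_g$ if,
for each $\phi\in W^{1,2}_0\cap L^\infty(B_1,\R^m)$, the function
$t\mapsto E_g(u+t\phi)$ is differentiable at $t=0$ with derivative zero.

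\begin{theorem}[Sharpness of the Lipschitz condition]\label{hild}
Let $\delta\in(0,1)$, and let $\varpi:[0,\infty)\to[0,\infty)$ be concave and
increasing, with $\varpi(0)=0$ and $\varpi(t)/t\to\infty$ as $t\downarrow0$.
Then there exists a metric $g$ on $\R^{11}$ with
\begin{equation}\label{modulus}
|g(y)-I|\le\delta,\qquad |g(y)-g(z)|\le\varpi(|y-z|)\qquad\text{for all }y,z,
\end{equation}
such that $E_g$ has a nowhere continuous critical point $u$. We can arrange
either one of the following in addition:
\begin{enumerate}
\item $g$ is smooth;
\item $u$ is bounded, and $g$ is smooth away from a circle and Euclidean
outside a ball.
\end{enumerate}
In both cases $u$ solves the Euler--Lagrange system
$\Delta u^k+\Gamma^k_{ij}(u)\nabla u^i\cdot\nabla u^j=0$ in distributions, and
the second term is integrable.
\end{theorem}

In the first case the target is homogeneously regular, so all minimisers are
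smooth. In the second case we may place $g$ on a torus. Thus H\'elein's theorem
also fails for a compact target whose metric is H\"older continuous with every
exponent less than one.

Singular solutions occur already in the classical setting of surfaces in
three-space.

\begin{theorem}\label{surface}
There exist a smooth, properly embedded surface of revolution $N\subset\R^3$
and a weakly harmonic map $u\in W^{1,2}(B_1,N)$ which is essentially unbounded
near every point of a diameter of $B_1$. For any $\delta$ and $\varpi$ as
above, $u$ is a critical point of $E_g$ for some smooth metric $g$ on $\R^3$
satisfying \eqref{modulus}.
\end{theorem}

Discontinuous solutions of planar systems with quadratic growth go back to
Frehse \cite{frehse}, and unbounded extremals of variational integrals can be
found in Beck and Frehse \cite{beck_frehse}. These examples have a single
singular point, and do not come from conformally invariant Lagrangians. The
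next result shows that \eqref{hm} has no example of that kind, and identifies
what goes wrong in ours.

\begin{theorem}[Regularity]\label{reg}
Let $N\subset\R^m$ be any smooth, properly embedded submanifold and let
$u\in W^{1,2}(B_1,N)$ be weakly harmonic. Then $u$ is smooth on an open set if
and only if its Hopf differential $\partial_zu\cdot\partial_zu$ is holomorphic
there. Moreover, isolated singularities of $u$ are removable.
\end{theorem}

For compact targets these statements are due to Gr\"uter \cite{gruter}, Schoen
\cite{schoen} and Sacks and Uhlenbeck \cite{su}. To dispense with bounds on
$N$ we combine the approach of Gr\"uter and Schoen with the argument behind
Topping's diameter estimate \cite{topping}.

To describe the construction we need an intrinsic notion of solution. We say
that $u\in W^{1,2}(B_1,N)$ is \emph{critical under compact variations} if
\begin{equation}\label{crit}
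\int_{B_1}\nabla u\cdot\nabla\big(\phi\,Y(u)\big)=0
\end{equation}
for all $\phi\in C_c^\infty(B_1)$ and all smooth, compactly supported vector
fields $Y$ on $N$. Theorems \ref{main} and \ref{hild} will be deduced from the
following result, in which $\Sigma=8^{-1/2}SO(3)\subset\R^9$.

\begin{theorem}[Main supporting theorem]\label{support}
There is a smooth function $\rho:\R\to(0,1)$ with $-\frac12\le\rho'\le0$ such
that, writing $H(t)=\int_0^t(1-\frac38\rho'^2)^{1/2}$, the manifold
\begin{equation}\label{target}
N=\{(H(t),\rho(t)v):t\in\R,\ v\in\Sigma\}\subset\R^{10}
\end{equation}
admits a map $u=(H(s),\rho(s)v)\in W^{1,2}(B_1,N)$ for which
\begin{enumerate}
\item $u$ is critical under compact variations and constant on $\partial B_1$;
\item $s\ge0$, and $s$ is essentially unbounded on every non-empty open set;
\item we have
\begin{equation}\label{key}
\int_{B_1}|\rho''(s)||\nabla s|^2+\rho(s)|\nabla v|^2<\infty.
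\end{equation}
\end{enumerate}
\end{theorem}

The target is a chain of cylinders of rapidly decreasing radius, joined by
short cones. We minimise the energy among maps with a prescribed dense set of
vortices, around each of which $v$ follows a non-contractible loop. The main
difficulty is \eqref{key}, because the energy controls only
$\rho^2|\nabla v|^2$. We obtain it by surrounding each vortex with a tiny ring
of very many further vortices. The ring drags the map to the far end of the
next cylinder, so that little energy is spent in winding around that cylinder.

Several ingredients have precedents. Rivi\`ere \cite{riviere_acta} inserted a
dense set of dipoles to build nowhere continuous harmonic maps from the
\emph{three}-dimensional ball to $S^2$. Harmonic maps into non-compact targets
with prescribed singularities were obtained by minimisation by Weinstein
\cite{weinstein}. Thin ends are known to obstruct the approximation of Sobolev
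maps by bounded ones \cite{hs,bpvs}. Our comparison maps come from the
projection method of Hardt, Kinderlehrer and Lin \cite{hkl}.

\begin{remark}
The manifold \eqref{target} will have unbounded curvature. If one asks only
for \eqref{crit}, then nowhere continuous solutions exist in every hyperbolic
surface with a cusp, as we show in Section \ref{cusp}. We do not know whether
the target in Theorem \ref{main} can be a surface.
\end{remark}

After some preliminaries in Section \ref{prelim}, we prove Theorem
\ref{support} in Section \ref{proof_support} and deduce Theorems \ref{main} and
\ref{hild} in Section \ref{proof_main}. Section \ref{proof_surface} adapts the
construction to give Theorem \ref{surface}. Theorem \ref{reg} is proved in
Section \ref{proof_reg}, independently of the rest, and the hyperbolic example
comes last.

\section{Preliminaries}\label{prelim}

We first compare the two notions of solution, set up the class in which we
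will minimise, and prove an estimate for subharmonic functions. Some known
results are gathered in the appendix.

\subsection{Compact variations}

\begin{lemma}\label{upgrade}
Let $N\subset\R^m$ be properly embedded. If $u$ is critical under compact
variations and $\II(u)(\nabla u,\nabla u)\in L^1(B_1)$, then $u$ is weakly
harmonic.
\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty(B_1,\R^m)$ and $\chi\in C_c^\infty(\R^m)$, and split
$\chi(u)\phi$ into parts tangent and normal to $N$. We apply \eqref{crit} to
the first and the definition of $\II$ to the second, and get
$$-\int\nabla u\cdot\nabla(\chi(u)\phi)
=\int\chi(u)\,\phi\cdot\II(u)(\nabla u,\nabla u).$$
Now let $\chi$ increase to $1$ with $\|\nabla\chi\|_{L^\infty}\to0$.
\end{proof}

\subsection{Maps with prescribed vortices}\label{class}

Let $\rho:\R\to(0,1)$ be smooth with $-\frac12\le\rho'\le0$. Since
$|v|^2=\frac38$ on $\Sigma$, the manifold \eqref{target} carries the metric
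$dt^2+\rho(t)^2g_\Sigma$. It is properly embedded because $H'\ge\frac12$. If
$\gamma$ is a geodesic in $\Sigma$, the acceleration of the curve
$\tau\mapsto(H(t+a\tau),\rho(t+a\tau)\gamma(\tau))$ is
$$a^2(H'',\rho''\gamma)+2a\rho'(0,\gamma')+\rho(0,\gamma'').$$
The middle term is tangent to $N$, and $|H''|\le|\rho''|$. Hence
$u=(H(s),\rho(s)v)$ satisfies
\begin{equation}\label{II}
|\II(u)(\nabla u,\nabla u)|\le
C\big(|\rho''(s)||\nabla s|^2+\rho(s)|\nabla v|^2\big).
\end{equation}

We identify $\R^4$ with the quaternions, so that $S^1\subset S^3$, and let
$\Ad:S^3\to SO(3)$ be the usual double cover. Then $8^{-1/2}\Ad$ is a local
isometry onto $\Sigma$. Given $\omega\in W^{1,1}(B_1,S^1)$ with trace $1$, we
set
$$A=\frac1{2i}\,\bar\omega\nabla\omega\in L^1(B_1,\R^2),\qquad
Df=\nabla f+iAf$$
for quaternion-valued $f$. A pair consisting of $s\in W^{1,2}_0(B_1)$ and a
measurable map $\nu:B_1\to S^3$ is \emph{admissible} if $\psi:=\rho(s)\nu$
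satisfies
$$\psi-\rho(0)\in W^{1,1}_0(B_1,\R^4),\qquad D\psi\in L^2.$$
Derivatives of $\nu$ are understood as approximate derivatives. If $\zeta$ is
bounded, Lipschitz and zero near $+\infty$, then
$\zeta(s)\nu=(\zeta/\rho)(s)\psi$ lies in $W^{1,1}$. We will often take
$\zeta$ to be
$$\zeta_L(t)=\min\{1,(L-t)_+\}.$$

To an admissible pair we associate
$$v=8^{-1/2}\Ad(\sqrt\omega\,\nu),\qquad u=(H(s),\rho(s)v),$$
where the choice of square root is immaterial. The map $u$ is a Lipschitz
function of $(s,\omega,\psi)$, so it lies in $W^{1,1}$ and has constant trace.
Since $\nabla(\sqrt\omega\,\nu)=\sqrt\omega\,D\nu$ for any local branch, we
have $|\nabla v|=|D\nu|$. Also $D\nu\perp\nu$. Therefore $u\in W^{1,2}(B_1,N)$,
with Dirichlet energy
\begin{equation}\label{energy}
E(s,\nu):=\int_{B_1}|\nabla s|^2+\rho(s)^2|D\nu|^2
=\int_{B_1}(1-\rho'(s)^2)|\nabla s|^2+|D\psi|^2.
\end{equation}

The vortices of $\omega$ enter through one inequality. Suppose that $\omega$
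is smooth and of degree one on a circle $\Gamma$, and that
$f\in W^{1,1}(\Gamma,\R^4)$. Continuing $\sqrt\omega f$ once around $\Gamma$
from any starting point reverses its sign, so
\begin{equation}\label{flip}
\max_\Gamma|f|\le\int_\Gamma|Df|.
\end{equation}

\subsection{An estimate for subharmonic functions}

\begin{lemma}\label{pin}
There exists $K_0<\infty$ with the following property. Let $n\ge2$, let
$x_0,\dots,x_{2n}$ be points spaced $2\ell$ apart along a line, and let $U$ be
an open set containing the closed discs of radius $(2n+1)\ell$ about them.
Suppose that $w\in W^{1,2}(U)$ is non-negative and subharmonic, that
$b\in L^2(U)$ satisfies $b\ge|\nabla w|$, and that for each $i$ we have
\begin{equation}\label{pinhyp}
\max_{\partial B_\sigma(x_i)}w\le\int_{\partial B_\sigma(x_i)}b
\end{equation}
for a set of radii $\sigma\in(\ell/4,\ell/2)$ of measure at least $\ell/8$.
Then
$$w^2\le\frac{K_0}{\ln n}\int_Ub^2\qquad\text{on }\bigcup_iB_{3\ell}(x_i).$$
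\end{lemma}

\begin{proof}
We use the upper semicontinuous representative of $w$. It is the pointwise
limit of its mollifications, so it is absolutely continuous on almost every
circle about any given point. By \eqref{pinhyp} and the Cauchy--Schwarz
inequality, there is a circle $\Gamma_i$ about $x_i$, of radius in
$(\ell/4,\ell/2)$, on which $w^2\le C\int_{B_\ell(x_i)}b^2$.

Fix $i$, which by symmetry we may assume is at most $n$, and let $S$ be the
supremum of $w$ over $B_{3\ell}(x_i)$. If $2\le j\le n$ and
$|\sigma-2j\ell|<\ell/4$, then $\partial B_\sigma(x_i)$ encloses
$B_{3\ell}(x_i)$ and meets $\Gamma_{i+j}$. For almost every such $\sigma$, the
maximum principle gives
$$S\le\max_{\partial B_\sigma(x_i)}w
\le\max_{\Gamma_{i+j}}w+\int_{\partial B_\sigma(x_i)}b.$$
Squaring and averaging over $\sigma$, we find
$$S^2\le Cj\int_{B_{(2j+1)\ell}(x_i)\setminus B_{(2j-1)\ell}(x_i)}b^2.$$
These annuli are disjoint. Divide by $j$ and sum from $2$ to $n$.
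\end{proof}

\section{Proof of the main supporting result, Theorem \ref{support}}
\label{proof_support}

\emph{Step 1: the vortices.}
Fix a dipole $\omega_*:\R^2\to S^1$ which equals
$\frac z{|z|}\frac{\bar z-3/4}{|z-3/4|}$ for $|z|<\frac45$, equals $1$ for
$|z|>\frac78$, and is smooth away from $0$ and $\frac34$. Note that
$\nabla\omega_*\in L^1$. Fix also a dense sequence $q_1,q_2,\dots$ in $B_1$.

We construct maps $\omega_k\in W^{1,1}(B_1,S^1)$, each equal to $1$ near
$\partial B_1$ and smooth outside a finite set $X_k$, and we write
$A_k=\frac1{2i}\bar\omega_k\nabla\omega_k$. Start with $\omega_0=1$,
$X_0=\emptyset$ and $\rho_0=\ell_0=1$. At stage $k\ge1$ we make three choices,
in the following order.
\begin{enumerate}
\item Put $Y_k=X_{k-1}\cup\{q_k\}$. Choose $r_k>0$ so small that the discs
$B_{4r_k}(y)$, $y\in Y_k$, have disjoint closures in $B_1$, that
\begin{equation}\label{radii}
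8r_k\,\#Y_k\le\ell_{k-1}/16,
\end{equation}
and that some non-negative $\phi_k\in C_c^\infty(B_1)$, equal to $1$ on these
discs, has $\|\nabla\phi_k\|_{L^2}\le2^{-k-1}/(k+1)$. This is possible because
points have zero capacity. Let $Q_k$ be the union of the closed squares of
side $2r_k$ centred at the points of $Y_k$.
\item Since $A_{k-1}$ is bounded outside $Q_k$, we can choose $\rho_k>0$ with
\begin{equation}\label{thin}
\rho_k\le\frac{\rho_{k-1}}{16},\qquad
\rho_k\int_{B_1\setminus Q_k}|A_{k-1}|^2\le2^{-k}.
\end{equation}
\item Choose an integer $n_k\ge2$ with
\begin{equation}\label{many}
\ln n_k\ge2^{10}K_0(k+1)^2\rho_k^{-4},
\end{equation}
and set $\ell_k=r_k/(2n_k)$. Divide each side of each square into $2n_k$ equal
segments, and call their endpoints the \emph{nodes} of stage $k$. Define
$$\omega_k=\omega_{k-1}\prod_{\text{nodes }x}
\omega_*\Big(\frac{\cdot-x}{\ell_k}\Big),\qquad
F_k=Q_k\cup\bigcup_{\text{nodes }x}B_{3\ell_k}(x).$$
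\end{enumerate}

The set $F_k$ lies within the discs $B_{4r_k}(y)$, and $A_k=A_{k-1}$ outside
$F_k$. By \eqref{radii} we have $\ell_k\le\ell_{k-1}/2$ and
$$\|A_k-A_{k-1}\|_{L^1}\le Cn_k\ell_k\,\#Y_k\le C\ell_{k-1}.$$
Also $\sum|F_k|<\infty$, so almost every point lies in only finitely many
$F_k$. Hence $\omega_k$ converges in $W^{1,1}$ to a map $\omega$ with trace
$1$, and
\begin{equation}\label{frozen}
A=A_k\qquad\text{outside }\bigcup_{j>k}F_j.
\end{equation}

Let $x$ be a node of stage $k$ and let $\sigma\in(\ell_k/4,\ell_k/2)$. Then
$\omega_k$ is smooth and of degree one on $\partial B_\sigma(x)$, since every
factor except the dipole at $x$ is smooth in $B_{\ell_k}(x)$. By
\eqref{radii}, the radii for which this circle meets $\bigcup_{j>k}F_j$ have
measure at most $\sum_{j\ge k}\ell_j/16\le\ell_k/8$. So for any
$f\in W^{1,1}(B_1,\R^4)$,
\begin{equation}\label{good}
\text{\eqref{flip} holds on $\partial B_\sigma(x)$ for a set of such $\sigma$
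of measure at least $\ell_k/8$.}
\end{equation}

\medskip
\emph{Step 2: the target.}
We take $\rho=\rho_1$ on $(-\infty,1]$, and $\rho=\rho_{k+1}$ on
$[k+\frac12,k+1]$ for $k\ge1$. On $[k,k+\frac12]$ we let $\rho'$ fall
monotonically from $0$ to $-\frac12$ and later rise monotonically back to $0$.
Making these two transitions short, we obtain a smooth function with
\begin{equation}\label{profile}
\rho'=-\tfrac12\quad\text{wherever }2\rho_{k+1}\le\rho\le\tfrac12\rho_k,
\qquad\int_k^{k+1}|\rho''|=1.
\end{equation}

\medskip
\emph{Step 3: minimisation.}
Consider $s_0=\sum_k(k+1)\phi_k$ and $\nu_0=1$, for which
$\|\nabla s_0\|_{L^2}\le\frac12$ and $|D\nu_0|=|A|$. At almost every point
where $A\ne0$ there is a largest $k$ such that $F_k$ contains the point. There
we have $A=A_k$ and $\rho(s_0)\le\rho_{k+1}$, and the point is outside
$Q_{k+1}$. By \eqref{thin},
$$E(s_0,\nu_0)\le\frac14+\sum_{k\ge1}\rho_{k+1}^2
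\int_{B_1\setminus Q_{k+1}}|A_k|^2\le1,$$
and in particular this pair is admissible.

Take a minimising sequence of admissible pairs $(s_j,\nu_j)$. Since
$|\nabla\psi_j|\le|D\psi_j|+|A|$, the gradients $\nabla\psi_j$ are
equi-integrable. After passing to a subsequence, $s_j\rightharpoonup s$ in
$W^{1,2}$ and $\psi_j\rightharpoonup\psi$ in $W^{1,1}$, and both converge
almost everywhere. Then $|\psi|=\rho(s)$ and $D\psi_j\rightharpoonup D\psi$ in
$L^2$. Both terms on the right of \eqref{energy} are lower semicontinuous, so
$(s,\nu)$ with $\nu=\psi/\rho(s)$ is a minimiser, and $E(s,\nu)\le1$. We have
$s\ge0$, because replacing $s$ by $s_+$ does not change $\psi$.

Let $\phi$ and $\xi$ belong to $W^{1,2}_0\cap L^\infty$ and vanish on
$\{s>L\}$ for some $L$, with $\phi$ real and $\xi$ an imaginary quaternion.
Then $(s+t\phi,\nu e^{t\xi})$ is admissible, as right multiplication commutes
with left multiplication by $i$. This variation replaces $v$ by
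$v\,\Ad(e^{t\xi})$. The corresponding vector fields on $N$, namely
$\partial_t$ and the left-invariant fields on $\Sigma$, form a global frame.
So every field in \eqref{crit} arises from such a variation, and the first
part of the theorem follows.

Taking $\xi=0$ gives
\begin{equation}\label{seq}
\int\nabla s\cdot\nabla\phi=\int\mu\phi,\qquad
\mu:=\rho(s)|\rho'(s)||D\nu|^2\ge0.
\end{equation}
This extends to every non-negative $\phi\in W^{1,2}_0\cap L^\infty$: insert
$\zeta_L(s)\phi$, let $L\to\infty$, and use monotone convergence on the right.
In particular $s$ is superharmonic. Define the non-increasing function
$M(t)=\int_{\{s>t\}}\mu$. Choosing $\phi=\min\{(s-a)_+,b-a\}$ we obtain
\begin{equation}\label{flux}
\int_{\{a<s<b\}}|\nabla s|^2=\int_a^bM(t)\,dt\qquad(0\le a<b).
\end{equation}
Since $\mu$ vanishes where $s\le1$, it follows that
\begin{equation}\label{sum}
\int\mu=M(1)\le\sum_{k\ge1}M(k)\le\int_0^\infty M\le1.
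\end{equation}

\medskip
\emph{Step 4: the vortices force $s$ to be large.}
We claim that for every $k\ge1$,
\begin{equation}\label{pinned}
\rho(s)\le\rho_k/4\qquad\text{almost everywhere on }F_k.
\end{equation}
Let $c\in(k,k+1)$ satisfy $\rho(c)=\rho_k/8$. The function $w=(c-s)_+$ is
subharmonic and bounded by $k+1$. The map $f=w\nu$ lies in $W^{1,1}$, and
$|Df|^2=|\nabla w|^2+w^2|D\nu|^2$. As $\rho(s)\ge\rho_k/8$ wherever $w>0$,
$$\int|Df|^2\le64(k+1)^2\rho_k^{-2}.$$
By \eqref{good}, Lemma \ref{pin} applies with $b=|Df|$ to the nodes on each
side of each square of stage $k$. With \eqref{many}, it gives $w\le\rho_k/4$
on the discs $B_{3\ell_k}(x)$. These cover $\partial Q_k$, so the same bound
holds on all of $F_k$ by the maximum principle. Since $|\rho'|\le\frac12$,
this proves \eqref{pinned}.

Thus $s>k$ almost everywhere near $q_k$. Every non-empty open set contains
$q_k$ for infinitely many $k$, and the second part of the theorem follows.

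\medskip
\emph{Step 5: the estimate on the cylinders.}
Fix $k\ge2$ and set
$$T_k=\{\tfrac12\rho_k\le\rho(s)\le2\rho_k\},\qquad
G_k=\{\tfrac14\rho_k<\rho(s)<4\rho_k\}\subset\{k-1<s<k+1\}.$$
By \eqref{pinned}, $G_k$ meets $\bigcup_{j\ge k}F_j$ in a null set. Hence
\eqref{frozen} and \eqref{thin} give
\begin{equation}\label{Aest}
\rho_k\int_{G_k}|A|^2\le2^{-k}.
\end{equation}
On $G_k\setminus T_k$ we have $\rho'(s)=-\frac12$ by \eqref{profile}. So there
$\mu=\frac12\rho(s)|D\nu|^2$, and $s$ ranges over two intervals of total length
less than $5\rho_k$. Using the definition of $M$ for the first term and
\eqref{flux} for the second, we get
\begin{equation}\label{ends}
\rho_k\int_{G_k\setminus T_k}\big(|D\nu|^2+\rho_k^{-2}|\nabla s|^2\big)
\le CM(k-1).
\end{equation}

We now build a competitor. Let $\eta$ be the piecewise linear function which
is $1$ on $[\frac12,2]$ and $0$ outside $(\frac14,4)$, and put
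$$Z=\eta(\rho(s)/\rho_k),\qquad f=(1-Z)\,\zeta_{k+3}(s)\,\nu\in W^{1,1}.$$
Then $f=0$ on $T_k$, and $f=\nu$ on $\{s\le k+2\}\setminus G_k$. On
$G_k\setminus T_k$ we have
$|\nabla f|\le|D\nu|+|A|+C\rho_k^{-1}|\nabla s|$. Let $\tilde f$ be the
$S^3$-valued map that Lemma \ref{project} associates to $f$ and $G_k$. Define
$\tilde\nu=\tilde f$ on $G_k$ and $\tilde\nu=\nu$ elsewhere. We have
$$\rho(s)\tilde\nu-\psi
=\min\{s,1\}\,\zeta_{k+2}(s)\big(\rho(s)\tilde f-\psi\big)\in W^{1,1}_0,$$
and both $\nabla\tilde f$ and $A$ are square integrable on $G_k$. Therefore
$(s,\tilde\nu)$ is admissible. Since $\rho(s)$ is comparable to $\rho_k$ on
$G_k$, minimality gives
$$\int_{G_k}|D\nu|^2\le C\int_{G_k}|D\tilde\nu|^2
\le C\int_{G_k\setminus T_k}\big(|D\nu|^2+\rho_k^{-2}|\nabla s|^2\big)
+C\int_{G_k}|A|^2.$$
With \eqref{Aest} and \eqref{ends}, this becomes
\begin{equation}\label{tube}
\int_{T_k}\rho(s)|D\nu|^2\le C\big(M(k-1)+2^{-k}\big),
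\end{equation}
where $C$ is universal. By \eqref{sum} the right-hand side is summable over
$k\ge2$.

On the set $\{\rho(s)\ge\rho_1/2\}$ the integral of $\rho(s)|D\nu|^2$ is at
most $2/\rho_1$, by the energy bound. Outside this set and the $T_k$ we have
$\rho(s)|D\nu|^2=2\mu$, which is integrable. Finally \eqref{flux},
\eqref{profile} and \eqref{sum} give
$$\int|\rho''(s)||\nabla s|^2=\int_1^\infty|\rho''|M\le\sum_{k\ge1}M(k)\le1.$$
As $|\nabla v|=|D\nu|$, we have proved \eqref{key}. \qed

\section{Proof of the failure of regularity, Theorems \ref{main} and
\ref{hild}}\label{proof_main}

Let $u$ be the map of Theorem \ref{support}. By \eqref{II} and \eqref{key},
the right-hand side of \eqref{hm} is integrable, so $u$ is weakly harmonic by
Lemma \ref{upgrade}. Its first component satisfies $u^1=H(s)\ge s/2$. This
proves Theorem \ref{main}.

For Theorem \ref{hild} we change the ambient metric in a very thin
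neighbourhood of the target, so as to make the target totally geodesic.

\begin{lemma}\label{metric}
Let $W\subset\R^m$ be open, let $N\subset W$ be a smooth submanifold which is
closed in $W$, and let $u\in W^{1,2}(B_1,N)$ be weakly harmonic. Given $\delta$
and $\varpi$ as in Theorem \ref{hild}, there is a metric $g$ on $\R^m$, smooth
on $W$ and satisfying \eqref{modulus}, such that $u$ is a critical point of
$E_g$ and
$$\Gamma(u)(\nabla u,\nabla u)=-\II(u)(\nabla u,\nabla u).$$
If $u$ is bounded then we may take $g=I$ outside a ball.
\end{lemma}

\begin{proof}
Extend $\II$ to a smooth field $S$ on $W$ of symmetric bilinear maps
$\R^m\times\R^m\to\R^m$. Take a locally finite partition of unity $\{\chi_j\}$
on $W$ with compact supports of diameter at most one, and discard those
members which vanish on the essential range of $u$. Near $N$, let $n(y)$ be $y$
minus its nearest point in $N$. Fix a smooth $\eta:[0,\infty)\to[0,1]$ which
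is $1$ near zero and $0$ on $[\frac12,\infty)$. For small $\epsilon_j>0$ the
formula
$$g_j=2\,b_j\cdot\chi_jS,\qquad b_j=\eta(|n|/\epsilon_j)\,n,$$
extended by zero, defines a smooth, compactly supported symmetric tensor on
$\R^m$.

There are constants $C_j\ge\|\chi_jS\|_{C^1}$, independent of $\epsilon_j$,
with $|g_j|\le C_j\epsilon_j$ and $|\nabla g_j|\le C_j$. Since $\varpi$ is
concave and increasing,
$$|g_j(y)-g_j(z)|\le2C_j\min\{|y-z|,\epsilon_j\}
\le\frac{2C_j\epsilon_j}{\varpi(\epsilon_j)}\,\varpi(|y-z|).$$
We choose the $\epsilon_j$ so small that $\sum C_j\epsilon_j\le\delta$ and
$\sum2C_j\epsilon_j/\varpi(\epsilon_j)\le1$. Then $g=I+\sum g_j$ satisfies
\eqref{modulus} and is smooth on $W$. It is Euclidean outside a ball if $u$ is
bounded.

Along $N$ we have $g_j=0$, and $dn$ is the projection onto the normal space.
So $g_j$ has no tangential derivatives there, and
$(\partial_\phi g_j)(X,X)=2\chi_j\,\phi\cdot\II(X,X)$ for $X$ tangent to $N$ and
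$\phi\in\R^m$. This gives the formula for $\Gamma$.

Now let $\phi\in W^{1,2}_0\cap L^\infty$ and $u_t=u+t\phi$, and put
$J_j(t)=\int g_j(u_t)(\nabla u_t,\nabla u_t)$. For each $j$,
$$J_j(0)=0,\qquad J_j'(0)=2\int\chi_j(u)\,\phi\cdot\Delta u.$$
For $|t|\le1$, with $C$ depending only on $u$ and $\phi$, we have
$|b_j(u_t)|\le\min\{\epsilon_j,C|t|\}$ and
$$\int|(\chi_jS)(u_t)(\nabla u_t,\nabla u_t)|
\le\int\chi_j(u)|\Delta u|+CC_j|t|.$$
Hence $|J_j(t)/t|\le C\int\chi_j(u)|\Delta u|+CC_j\epsilon_j$, which is
summable in $j$. We may therefore differentiate term by term, to find
$$\frac d{dt}\Big|_{t=0}E_g(u_t)
=2\int\nabla u\cdot\nabla\phi+2\int\phi\cdot\Delta u=0.\qedhere$$
\end{proof}

The first case of Theorem \ref{hild} follows by applying the lemma, with
$W=\R^{11}$, to the map of Theorem \ref{main}.

For the second case we coil up the target. Let $\gamma:\R\to\R^2$ parametrise
the spiral $\theta\mapsto(1+e^{-\theta})e^{i\theta}$ by arc length. Then
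$\Psi(y^1,y')=(\gamma(y^1),y')$ is an isometric embedding of $\R^{10}$ in
$\R^{11}$ with bounded second derivatives. Since $\rho\to0$ at $+\infty$, the
submanifold $\Psi(N)$ is closed in $W=\R^{11}\setminus(S^1\times\{0\})$.
Testing \eqref{hm} with $d\Psi(u)^T\phi$ shows that
$$\Delta(\Psi\circ u)=d\Psi(u)\Delta u+(\gamma''(u^1),0)|\nabla u^1|^2\in L^1,$$
which is the harmonic map equation for $\Psi(N)$. The map $\Psi\circ u$ is
bounded because $u^1\ge0$. On any disc, the essential range of the Sobolev
function $u^1$ is an interval which is unbounded above. So $\Psi\circ u$ has
essential oscillation at least $2$ on every disc. Lemma \ref{metric} completes
the proof. \qed

\section{Proof of the example in $\R^3$, Theorem \ref{surface}}
\label{proof_surface}

We replace $\Sigma$ by $S^1\subset\mathbb C$ and take $H'=(1-\rho'^2)^{1/2}$.
Then \eqref{target} defines a surface of revolution, and \eqref{II} still
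holds. Lemma \ref{project} is false for the circle. In its place we use a
reflection symmetry, which confines the angular variable to $[0,\pi]$. Let $J$
be the horizontal diameter of $B_1$, let $B_1^+$ be the upper half disc, and
take the $q_k$ dense in $J$.

Instead of $\omega_k$ we construct signs $\varepsilon_k:J\to\{\pm1\}$, each
with a finite set $X_k$ of jumps, starting from $\varepsilon_0=1$. Stage $k$ of
Step 1 is modified as follows.
\begin{enumerate}
\item Choose $Y_k$, $r_k$ and $\phi_k$ as before, and let $Q_k$ be the union
of the segments $[y-r_k,y+r_k]$, $y\in Y_k$.
\item Choose a Lipschitz function $\vartheta_k:B_1^+\to[0,\pi]$ with
$e^{i\vartheta_k}=\varepsilon_{k-1}$ on $J\setminus Q_k$. We take
$\vartheta_1=0$. For $k\ge2$, the function $\vartheta_{k-1}$ already has the
required values on $J\setminus F_{k-1}$, so by a convex combination we arrange
that $\vartheta_k=\vartheta_{k-1}$ outside the discs $B_{4r_{k-1}}(y)$,
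$y\in Y_{k-1}$. Then choose $\rho_k\le\rho_{k-1}/16$ with
$\rho_k\int_{B_1^+}|\nabla\vartheta_k|^2\le2^{-k}$.
\item Define $n_k$, $\ell_k$, the nodes on each segment, and the open set $F_k$
as before. Obtain $\varepsilon_k$ by redefining $\varepsilon_{k-1}$ on the
intervals $(y-r_k-\ell_k,y+r_k+\ell_k)$, so that within them it jumps exactly
at the nodes.
\end{enumerate}
Let $\varepsilon$ be the almost everywhere limit of the $\varepsilon_k$, and
define $\rho$ as in Step 2.

We minimise \eqref{energy}, with $D=\nabla$, over $s\in W^{1,2}_0(B_1)$ and
$\nu:B_1\to S^1$ such that $\psi=\rho(s)\nu\in W^{1,2}$ and
$$s(\bar x)=s(x),\qquad\nu(\bar x)=\overline{\nu(x)},\qquad
\psi=\varepsilon\rho(s)\ \text{ on $J$ in the trace sense.}$$
The computation in Step 3 shows that the pairs $(s_0,e^{i\vartheta_k})$,
suitably reflected, have energy at most $1$ when the energy is summed over the
two half discs. Their weak limit on $B_1^+$ has the required real trace, so it
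reflects to a pair in our class. The class is weakly closed, and hence
contains a minimiser with $E\le1$ and $s\ge0$. Replacing $\mathrm{Im}\,\psi$ by
$|\mathrm{Im}\,\psi|$ in $B_1^+$ and reflecting, we may assume that
$\nu=e^{i\vartheta}$ with $0\le\vartheta\le\pi$ in $B_1^+$.

The variations $(s+t\phi,\nu e^{it\xi})$ stay in the class when $\phi$ is even
and $\xi$ is odd. For the opposite parities the first variation vanishes by
symmetry. So $u=(H(s),\psi)$ is critical under compact variations, and
\eqref{seq}, \eqref{flux} and \eqref{sum} hold.

If $x$ is a node of stage $k$ and $\sigma\in(\ell_k/4,\ell_k/2)$ is such that
$\partial B_\sigma(x)$ avoids the later sets $F_j$, then $\varepsilon$ has
opposite signs at $x\pm\sigma$. For almost every such $\sigma$, the origin
therefore lies in the convex hull of the values of $f=w\nu$ on this circle,
and \eqref{flip} holds for $f$. Step 4 now gives \eqref{pinned}. In particular
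$u$ is essentially unbounded near every point of $J$.

In Step 5 we use the competitor $\tilde\nu=e^{i\tilde\vartheta}$, where
$$\tilde\vartheta=(1-Z)\vartheta+Z\vartheta_k\quad\text{in }B_1^+,$$
extended by reflection. It has the correct trace. Indeed $Z=0$ on the open set
$\bigcup_{j\ge k}F_j$, while $e^{i\vartheta_k}=\varepsilon$ on the rest of $J$.
We have $\tilde\vartheta=\vartheta_k$ on $T_k$ and
$\tilde\vartheta=\vartheta$ outside $G_k$, and in between
$$|\nabla\tilde\vartheta|\le|\nabla\vartheta|+\pi|\nabla Z|+|\nabla\vartheta_k|.$$
So minimality, \eqref{ends} and the choice of $\rho_k$ give \eqref{tube}. As
before \eqref{key} follows, and $u$ is weakly harmonic by Lemma \ref{upgrade}.
The last assertion of the theorem is Lemma \ref{metric} with $W=\R^3$. \qed

\section{Proof of the regularity, Theorem \ref{reg}}\label{proof_reg}

The theorem rests on the following lemma, which makes no reference to a
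target.

\begin{lemma}\label{cont}
If $u\in W^{1,2}(B_1,\R^m)$ has $\Delta u\in L^1$, and
$\Phi=\partial_zu\cdot\partial_zu$ is holomorphic, then $u$ is continuous.
\end{lemma}

Assume this for now. If the Hopf differential of a weakly harmonic map is
holomorphic on an open set, then the map is continuous there, and hence smooth
by Appendix \ref{bounded}. The converse is classical. Suppose next that $u$ is
smooth in a punctured disc, which we centre at the origin. Being integrable,
$\Phi$ has at worst a simple pole there. The map $\hat u(z)=u(z^2)$ has finite
energy, and its Laplacian is integrable on the punctured disc. Since a point
has zero capacity, $\Delta\hat u$ has no part supported at the origin. The Hopf
differential of $\hat u$ is $4z^2\Phi(z^2)$, which is holomorphic. So $\hat u$
is continuous, and $u$ is continuous and therefore smooth.

\begin{proof} (Lemma \ref{cont}.)
Following Schoen \cite{schoen}, we first make the map conformal. Let $P$ be
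holomorphic with $P'=-\Phi$, and set $U=(u,z+\bar P)$, with values in
$\R^{m+2}$. Then $U$ is weakly conformal, $\nabla U\ne0$ almost everywhere,
and $\Delta U=(\Delta u,0)$.

Let $B\subset\subset B_1$ be a disc on whose boundary $|U-y_0|\le a$, for some
point $y_0$. We claim that
\begin{equation}\label{osc}
\|U-y_0\|_{L^\infty(B)}\le a+8\|\nabla U\|_{L^2(B)}+C\|\Delta U\|_{L^1(B)}.
\end{equation}
By the Courant--Lebesgue lemma, every point is the centre of arbitrarily small
such discs with $a$ arbitrarily small. So \eqref{osc} implies the lemma.

We argue as in \cite{topping}. Put $R=8\|\nabla U\|_{L^2(B)}$ and
$d=|U-y_0|$. Let $x\in B$ be a point at which $d(x)>a+R$ and
\eqref{density} holds. For $0<r\le R$ write
$$\theta(r)=\frac1{r^2}\int_{B\cap\{|U-U(x)|<r\}}|\nabla U|^2,\qquad
\kappa(r)=\frac1r\int_{B\cap\{|U-U(x)|<r\}}|\Delta U|.$$
Apply \eqref{sobolev} to a cut-off function which is $1$ on $B_{r/2}(U(x))$,
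is supported in $B_r(U(x))$, and has gradient at most $3/r$. This gives
$$\theta(r/2)\le4\big(3\theta(r)+\kappa(r)\big)^2.$$
Now $\theta(R)\le\frac1{64}$. If $\kappa\le\frac1{64}$ on $(0,R]$, then
$\theta(2^{-j}R)\le\frac1{64}$ for all $j$, contrary to \eqref{density}. Hence
$d(x)$ belongs to the open set
$$T=\Big\{t\in\R:\int_{B\cap\{|d-t|<r\}}|\Delta U|>\frac r{64}
\text{ for some }r>0\Big\}.$$
The weak maximal inequality on the line gives
$|T|\le C\|\Delta U\|_{L^1(B)}$.

We have shown that $d$ takes values in $T'=T\cup[0,a+R]$ almost everywhere.
The Lipschitz function $\Lambda(t)=|[0,t]\setminus T'|$ takes only countably
many values on $T'$, so $\nabla\Lambda(d)=0$ almost everywhere. As
$\Lambda(d)$ has zero trace, it vanishes. Thus $d\le|T'|$, which is
\eqref{osc}.
\end{proof}

\section{Hyperbolic targets with a cusp}\label{cusp}

If we do not ask for the integrability of the right-hand side of \eqref{hm},
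then the rings of vortices are unnecessary, and the target can have constant
curvature.

\begin{theorem}
Let $N$ be a complete hyperbolic surface with a cusp. There exists
$u\in W^{1,2}(B_1,N)$, critical under compact variations, whose essential
range on each non-empty open set lies in no compact subset of $N$.
\end{theorem}

\begin{proof}
The surface is covered by $\R\times S^1$ with the metric
$dt^2+e^{-2t}d\vartheta^2$, and the end $t\to+\infty$ is mapped to the cusp.
It suffices to work in this cover.

Take distinct points $q_k$ dense in $B_1$. By truncating $\ln\ln(1/|x|)$ we
find non-negative functions $\sigma_k$ with
$\|\nabla\sigma_k\|_{L^2}\le2^{-k}$ and $e^{-\sigma_k}/|x|\in L^2(B_2)$,
supported in the disc of radius $\frac12(1-|q_k|)$ about the origin. Choose
$0<\ell_k<2^{-k}(1-|q_k|)$ such that $q_k'=q_k+\frac34\ell_k$ is none of the
$q_j$, and
$$\big\|e^{-\sigma_k}/|x|\big\|_{L^2(B_{2\ell_k})}\le2^{-k},\qquad
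\ell_k\le2^{-k-2}|q_k-q_j|\quad\text{for }j<k.$$
Let $\omega=\prod_k\omega_*((\cdot-q_k)/\ell_k)$, with $A$ as in Section
\ref{class}. We minimise the energy
$$\int|\nabla s|^2+e^{-2s}|2A+\nabla\xi|^2$$
of the map $(s,\omega e^{i\xi})$ over $s\in W^{1,2}_0(B_1)$ and
$\xi\in W^{1,1}_0(B_1)$. It is finite for $\xi=0$ and
$s=\sum_k\big(\sigma_k(\cdot-q_k)+\sigma_k(\cdot-q_k')\big)$.

Along a minimising sequence we may assume that $s\ge0$. By Trudinger's
inequality $e^s$ is bounded in $L^6$, so $2A+\nabla\xi$ is bounded in
$L^{3/2}$, and a weak limit is a minimiser. Varying $s$ and $\xi$ by functions
in $W^{1,2}_0\cap L^\infty$ gives \eqref{crit}.

The circles about $q_k$ which meet a disc $B_{\ell_j}(q_j)$ with $j>k$ have
radii in a set of finite measure with respect to $d\sigma/\sigma$. On almost
every other small circle about $q_k$, the field $2A+\nabla\xi$ has circulation
$2\pi$. So this field is not square integrable near $q_k$. Since the energy is
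finite, $s$ is not essentially bounded near $q_k$.
\end{proof}

\appendix
\section{Background and supporting results}

\subsection{Projection onto the sphere}

\begin{lemma}[Hardt--Kinderlehrer--Lin \cite{hkl}]\label{project}
Let $f\in W^{1,1}(B_1,\R^4)$ satisfy $|f|\le1$, and let $G\subset B_1$ be
measurable. There exists $\tilde f\in W^{1,1}(B_1,S^3)$, equal to $f$ wherever
$|f|=1$, such that
$$\int_G|\nabla\tilde f|^2\le C\int_G|\nabla f|^2$$
with $C$ universal.
\end{lemma}

\begin{proof}
For $|a|<\frac12$, let $\Pi_a(z)$ be the point at which the ray from $a$
through $z$ meets $S^3$. Then $\Pi_a$ fixes $S^3$, and
$|d\Pi_a(z)|\le C/|z-a|$. The average of $|z-a|^{-2}$ over $a$ is bounded
independently of $z$. By Fubini's theorem we can choose $a$ so that $f\ne a$
almost everywhere, $|\nabla f|/|f-a|\in L^1(B_1)$, and
$\int_G|\nabla f|^2|f-a|^{-2}\le C\int_G|\nabla f|^2$. Take
$\tilde f=\Pi_a\circ f$.
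\end{proof}

\subsection{A Sobolev inequality for conformal maps}

We need the inequality of Michael and Simon \cite{ms} for maps which are not
known to be continuous. Simon's two-dimensional proof, recorded in
\cite{topping}, carries over.

\begin{lemma}
Let $B$ be a disc, and let $U\in W^{1,2}(B,\R^m)$ be weakly conformal, with
$\nabla U\ne0$ almost everywhere and $\Delta U\in L^1$. Then for almost every
$x\in B$,
\begin{equation}\label{density}
\liminf_{r\downarrow0}\frac1{r^2}\int_{\{|U-U(x)|<r\}}|\nabla U|^2\ge2\pi.
\end{equation}
If $\chi\in C_c^\infty(\R^m)$ is non-negative and $\chi(U)$ has zero trace,
then
\begin{equation}\label{sobolev}
\int_B\chi(U)^2|\nabla U|^2\le
\Big(\int_B|\nabla\chi|(U)|\nabla U|^2+\chi(U)|\Delta U|\Big)^2.
\end{equation}
\end{lemma}

\begin{proof}
Write $e=|\nabla U|^2$. At almost every $x$, the function $e$ is approximately
continuous, and $U$ has an approximate differential which multiplies lengths
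by $(e(x)/2)^{1/2}>0$. This gives \eqref{density}.

Let $\beta$ be the integrand on the right of \eqref{sobolev}. For a bounded
Lipschitz vector field $V$ on $\R^m$, integration by parts gives
$$\int\chi(U)\,\nabla U\cdot\nabla(V(U))\le\int|V(U)|\,\beta.$$
Fix $y$ and put $d=|U-y|$, so that $|\nabla d|^2\le e/2$ by conformality. We
take $V(U)=(U-y)/\max\{d,r\}^j$ for $j=1,2$, and obtain
$$\int\frac{\chi(U)e}{\max\{d,r\}}\le2\int\beta,\qquad
\frac1{r^2}\int_{\{d<r\}}\chi(U)e\le\int\frac\beta d.$$
Let $r\downarrow0$. By \eqref{density}, the second inequality yields
$2\pi\chi(U(x))\le\int\beta/|U-U(x)|$ for almost every $x$. Multiply by
$\chi(U(x))e(x)$, integrate in $x$, and use the first inequality. The result
is $2\pi\int\chi(U)^2e\le2(\int\beta)^2$.
\end{proof}

\subsection{Regularity of bounded solutions}\label{bounded}

Suppose that a weakly harmonic map $u$ takes values in a compact part of a
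smooth submanifold. Then $-\Delta u=\Omega\cdot\nabla u$ for an antisymmetric
$\Omega$ with $|\Omega|\le C|\nabla u|$, by \cite{riviere}. Every $W^{1,2}$
solution of such a system on a disc, with $\Omega\in L^2$, lies in
$W^{1,q}_{loc}$ for all $q<\infty$; see Sharp and Topping
\cite[Theorem 1.1]{st}. Calder\'on--Zygmund and Schauder estimates applied to
\eqref{hm} then show that $u$ is smooth.

\end{document}
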